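# The Boltzmann–Grad limit in the whole space is uniform in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Boltzmann equation from hard-sphere dynamics in $\mathbb R^d$, $d\ge2$, uniformly for $0\le t<\infty$ and with no smallness assumption. The result holds for every global regular solution that is uniformly bounded by a Gaussian in velocity or has finite moment of inertia. Convergence for all times was previously known near vacuum, while for large data the known time range was of order $\log|\log\varepsilon|$. The proof combines the finite-time theorem of Deng, Hani and Ma with a new bound on late collisions. That bound is obtained in the moving frame that Duan and Zhang used for a gas bounded by an oscillating wall.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$, $0<\varepsilon\le1$ and $\mu=\varepsilon^{1-d}$. Write $z_i=(x_i,v_i)\in\mathbb R^{2d}$ and
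$$\mathcal D_N=\{Z=(z_1,\dots,z_N):|x_i-x_j|\ge\varepsilon\text{ for }i\ne j\}.$$
Particles move freely between collisions. When $x_i-x_j=\varepsilon\omega$ with $|\omega|=1$, particles $i$ and $j$ exchange the $\omega$-components of their velocities. Velocities are taken left-continuous in time.

Outside a null set, the flow is global, and its collisions are binary, non-simultaneous and finite in number. The flow preserves Lebesgue measure, momentum and energy. See [1], [12] and [5, Proposition 1.2].

For $0\le g\in L^1(\mathbb R^{2d})$, let $\Lambda_g$ be the measure on $\bigsqcup_{N\ge0}\mathcal D_N$ with density $\frac{\mu^N}{N!}g^{\otimes N}$. The initial state has the grand canonical law $\Lambda_{f_0}/\mathcal Z$, where $\mathcal Z\ge1$ is the total mass of $\Lambda_{f_0}$. The correlation functions $f_s^\varepsilon$ are defined by
$$\int f_s^\varepsilon(t)\,\phi=\mu^{-s}\,\mathbb E\sum_{i_1,\dots,i_s\text{ distinct}}\phi(z_{i_1}(t),\dots,z_{i_s}(t)).$$
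Dropping exclusion constraints gives $f_s^\varepsilon(0)\le f_0^{\otimes s}$. Hence
$$\mathbb E\sum_i\phi(z_i(0))\le\mu\int f_0\phi\quad(\phi\ge0),\qquad \mathbb EN^k\le C_k\mu^k.\tag{1.1}$$

The Boltzmann equation is
$$(\partial_t+v\cdot\nabla_x)f=Q(f,f)=\int_{\mathbb R^d}\int_{\mathbb S^{d-1}}((v-v_*)\cdot\omega)_+\,(f'f_*'-ff_*)\,d\omega\,dv_*,\qquad f(0)=f_0.$$
Here $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v_*+((v-v_*)\cdot\omega)\omega$. We write $Q=Q^+-Q^-$ for the gain and loss terms. Solutions are mild, that is, they satisfy the equation integrated along characteristics.

Our hypothesis on the data is that of [5]:

**(H)** $f_0\ge0$, $f_0\not\equiv0$, and for some $\beta>0$,
$$\sum_{k\in\mathbb Z^d}\ \sup_{|x-k|\le\sqrt d,\ v\in\mathbb R^d}e^{\beta|v|^2}\big(f_0+|\nabla_xf_0|\big)<\infty.$$

A solution on $[0,\infty)$ is *global regular* if for each $T$ there are $A_T,b_T>0$ such that $|f|\le A_Te^{-b_T|v|^2}$ on $[0,T]$.

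### 1.2 Previous results

Lanford [14] derived the Boltzmann equation for short times. Illner and Pulvirenti [13] derived it for all times for a sufficiently rare cloud in vacuum. For large data the best result is the following.

**Theorem** (Deng–Hani–Ma [5, Theorem 1]). *Assume (H) and $\int f_0=1$. Let $f$ be a solution on $[0,T]$ with $|f|\le Ae^{-b|v|^2}$ for some $A,b>0$. There is $\theta=\theta(d)>0$ such that, for all sufficiently small $\varepsilon$ and all $s\le|\log\varepsilon|$,*
$$\sup_{t\le T}\|f_s^\varepsilon(t)-f(t)^{\otimes s}\mathbf 1_{\mathcal D_s}\|_{L^1}\le\varepsilon^\theta.$$

The scaling $f\mapsto\lambda f(\lambda t,\lambda x,v)$, $\varepsilon\mapsto\varepsilon/\lambda$ removes the normalization of the mass. For fixed $s$, removing the indicator costs $O(\varepsilon^d)$. So under (H), every global regular solution satisfies
$$\lim_{\varepsilon\to0}\ \sup_{t\le T}\|f_s^\varepsilon(t)-f(t)^{\otimes s}\|_{L^1}=0\qquad\text{for all }s\ge1,\ T<\infty.\tag{1.2}$$
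In particular $f\ge0$. By (1.1) and Fatou's lemma, the mass and energy of $f(t)$ are at most those of $f_0$.

In the remark following their theorem, Deng, Hani and Ma consider global, uniformly bounded solutions. They state that their proof reaches times of order $\log|\log\varepsilon|$, or a power of it, and ask whether this can be improved, say to $|\log\varepsilon|$. The recent extensions to interaction potentials have the same restriction: [6] reaches $\log|\log\varepsilon|$, and [15] treats fixed finite intervals.

### 1.3 New results

To remove the free motion, set
$$f^\sharp(t,x,v)=f(t,x+tv,v),\qquad z_i^\sharp(t)=(x_i(t)-tv_i(t),\,v_i(t)).$$
The state $z_i^\sharp$ changes only when particle $i$ collides, so it has a final value $z_i^\sharp(\infty)$. Let $f_s^{\varepsilon\sharp}(t)$, $0\le t\le\infty$, be the correlation functions of the points $z_i^\sharp(t)$. For an interval $I$, let $K_I$ be the number of particles that collide at least once during $I$.

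**Theorem 1 (derivation for all times).** *Assume (H), and let $f$ be a global regular solution. Suppose that one of the following holds:*

- **(A)** *$f(t,x,v)\le Ae^{-b|v|^2}$ for all $t\ge0$, with fixed $A,b>0$;*
- **(B)** *$\int|x|^2f_0<\infty$.*

*Then for every $s\ge1$,*
$$\lim_{\varepsilon\to0}\ \sup_{0\le t<\infty}\|f_s^\varepsilon(t)-f(t)^{\otimes s}\|_{L^1}=0.\tag{1.3}$$
*Moreover, $f^\sharp(t)$ has a limit $f^\sharp(\infty)$ in $L^1$, and $f_s^{\varepsilon\sharp}(\infty)\to f^\sharp(\infty)^{\otimes s}$ in $L^1$. For every bounded measurable $\phi$,*
$$\lim_{\varepsilon\to0}\ \mathbb E\sup_{0\le t\le\infty}\Big|\frac1\mu\sum_i\phi(z_i^\sharp(t))-\int f^\sharp(t)\phi\Big|=0.\tag{1.4}$$

Case (A) is the setting of the question in [5], so in that setting convergence needs no restriction on time. We do not obtain the rate $\varepsilon^\theta$ or the range $s\le|\log\varepsilon|$ on the infinite interval. That quantitative form of the question remains open.

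Theorem 1 follows from a necessary and sufficient criterion.

**Theorem 2 (criterion).** *Assume (H), and let $f$ be a global regular solution. The following are equivalent, and they imply all the conclusions of Theorem 1.*

- (a) *(1.3) holds for $s=1$.*
- (b) *$f^\sharp(t)$ converges in $L^1$ as $t\to\infty$.*
- (c) *There are $T_k,R_k\to\infty$ with $\log R_k=o(\log T_k)$ and $\int_{|x-T_kv|>R_k}f(T_k)\to0$.*
- (d) *$\displaystyle\lim_{T\to\infty}\limsup_{\varepsilon\to0}\mu^{-1}\mathbb EK_{[T,\infty)}=0$.*

The next theorem uses neither [5] nor any solution of the Boltzmann equation.

**Theorem 3 (late collisions are rare).** *Let $f_0\ge0$ satisfy $\mathcal H:=\int f_0(1+|x|^2+|v|^2+\log^+f_0)<\infty$. Then for all $\varepsilon\in(0,1]$ and $T>0$,*
$$\mu^{-1}\,\mathbb EK_{[T,\infty)}\le\frac{C_d(1+\mathcal H)}{\log(1+T)}.$$

Finally, we give large data for which the derivation is unconditional.

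**Theorem 4 (large data).** *In each of the following cases there is a global solution satisfying (A), so Theorem 1 applies.*

- (i) *Let $\alpha,c>0$ be arbitrary. Let $f_0$ satisfy (H) and $|f_0-\alpha e^{-|x|^2-|v|^2}|\le\delta e^{-c(|x|^2+|v|^2)}$, where $\delta=\delta(\alpha,c,d)>0$ is small.*
- (ii) *Let $d=3$, and let $\chi,\Gamma_0\in C_c^1(\mathbb R^3)$ be arbitrary nonnegative, nonzero functions. Let $f_0=L\chi(x)\Gamma_0(v-Lx)$ with $L\ge L_0(\chi,\Gamma_0)$.*

The clouds in (ii) may be far from local equilibrium. The proof shows that they follow the nonlinear homogeneous relaxation for an effective time $\chi/3$, which can be arbitrarily long.

### 1.4 Method and credits

Duan and Zhang [8] fix a wall at position $X(t)$ by the change of variables
$$\bar t=\int_0^tX^{-2},\qquad \bar x=x/X,\qquad \bar v=Xv-\dot Xx.$$
We apply it in every direction and to every particle, with $X=1+t$. It turns hard spheres on $[0,\infty)$ into shrinking spheres on $[0,1)$. The whole future $[T,\infty)$ becomes a short interval, on which collision clusters can be summed for a product reference measure.

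The true state at time $T$ is correlated, and $L^1$ convergence at time $T$ does not by itself control later collisions. However, its entropy relative to the reference measure is $o(\log T)$ per particle. Under the reference measure, each particle that collides after $T$ costs a multiple of $\log T$. Comparing the two shows that few particles collide after $T$.

We use several other known ideas. Isotropic changes of variables of this kind have been applied to the Boltzmann equation itself, for example in [11, 17]. The decomposition into dynamical clusters, and the parametrization of a merger by its time and impact vector, follow [4]. Lemma 5 is the virial inequality of [12, 13]; see also [7]. The transfer of exponential bounds by an entropy inequality is familiar from hydrodynamic limits [10]. Case (A) uses Serre's compensated integrability [16].

## 2. The moving frame

In Sections 2–5, set
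$$X(t)=1+t,\qquad y=\frac{x}{X(t)},\qquad w=X(t)v-x.$$
At each time $dx\,dv=dy\,dw$, and $w$ is constant during free flight.

For $a\in\mathbb R^d$, let $B_a$ be the Galilean map
$$(x_i,v_i)\mapsto(x_i+X(t)a,\ v_i+a)\quad\text{for all }i.$$
It maps hard-sphere trajectories to hard-sphere trajectories with the same collisions. In the moving frame it is the translation $y_i\mapsto y_i+a$, and it leaves every $w_i$ unchanged.

**Lemma 5.** *The quantity $\sum_i|w_i(t)|^2$ is nonincreasing for $t\ge0$.*

*Proof.* It is constant between collisions and equals
$$X^2\sum|v_i|^2-2X\sum x_i\cdot v_i+\sum|x_i|^2.$$
Consider a collision with $x_i-x_j=\varepsilon\omega$. The incoming velocities satisfy $(v_i-v_j)\cdot\omega\le0$. The first and last sums do not change, and the middle sum increases by $\varepsilon|(v_i-v_j)\cdot\omega|$. ∎

For $I=[T,T')$ with $0\le T<T'\le\infty$, define
$$\kappa(I)=\int_IX(t)^{-d}\,dt.$$
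Then $\kappa(I)\le\min\{T'-T,\ (1+T)^{-1}\}$.

## 3. An exponential bound for the reference measure

**Proposition 6.** *Let $b>0$, let $h$ be any probability density on $\mathbb R^d$, and let $I=[T,T')$. Put*
$$g(x,v)=h(X(T)v-x)\,e^{-b|v|^2},$$
*and regard $K_I$ as a function of the configuration at time $T$. Then*
$$\int\kappa(I)^{-K_I/2}\,d\Lambda_g\le e^{C\mu},$$
*where $C$ depends only on $d$ and $b$.*

*Proof.* Write $\kappa=\kappa(I)$. All configurations are given at time $T$, and all constants depend only on $d$ and $b$.

**Step 1: clusters modulo Galilean maps.** Let an $n$-particle configuration $Z$ evolve in isolation. Let $\tau(Z)$ be the first time $t\ge T$ at which the graph of collisions in $[T,t]$ is connected. Thus $\tau=T$ if $n=1$. Set $\tau=\infty$ if there is no such time, if two spheres touch or overlap at time $T$, or if the trajectory is singular. Define
$$m(Z)=n+\sum_i|v_i-\bar v|^2,\qquad \bar v=\frac1n\sum_iv_i.$$
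The flow conserves $m$ and $\bar v$. Both $m$ and $\tau$ are invariant under $B_a$ and under relabelling.

On the slice $\{y_1=0\}$, consider the measure
$$d\nu_n=\frac{\mu^{n-1}}{n!}\prod_{i=1}^nh(w_i)\,dw_i\ \prod_{i=2}^ndy_i.$$
The integral of a $B_a$-invariant function does not depend on which particle is pinned at $y=0$. Invariant Lebesgue-null sets are $\nu_n$-null.

For $t\in I$, set
$$\lambda(t)=\frac b2\Big(1+\frac1\kappa\int_T^tX^{-d}\Big)\in\Big[\frac b2,\,b\Big],$$
and define
$$U_n(t)=\int_{\{\tau\le t\}}m\,e^{-\lambda(\tau)m}\,d\nu_n,$$
$$V_n(t)=\int_{\{\tau\le t\}}m\,e^{-\lambda(t)m}\,d\nu_n,\qquad W_n(t)=\int_{\{\tau\le t\}}m^2e^{-\lambda(t)m}\,d\nu_n.$$
The function $U_n$ is nondecreasing, and $U_1=e^{-b/2}\le1$. Since
$$e^{-\lambda(\tau)m}=e^{-\lambda(t)m}+\int_\tau^t\lambda'(r)\,m\,e^{-\lambda(r)m}\,dr,$$
Tonelli's theorem gives
$$U_n(t)=V_n(t)+\frac b{2\kappa}\int_T^tX(r)^{-d}\,W_n(r)\,dr.\tag{3.1}$$

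**Step 2: the last merger.** We claim that for $n\ge2$,
$$U_n(t)\le C_0\sum_{\substack{k+l=n\\k,l\ge1}}\int_T^tX(r)^{-d}\,V_k(r)\,W_l(r)\,dr.\tag{3.2}$$

Suppose $\tau(Z)\le t$. Just before time $\tau(Z)$, the collision graph has exactly two components, $S$ and $S^c$. Until that time they move as isolated systems.

Fix $S$, with $|S|=k$ and $|S^c|=l$, and pin a particle of $S^c$. Write $Z=(B_aZ',Z'')$, where $Z'$ and $Z''$ are pinned configurations of sizes $k$ and $l$. Then
$$d\nu_n(Z)=\mu\binom nk^{-1}d\nu_k(Z')\,d\nu_l(Z'')\,da.\tag{3.3}$$
Single and double primes refer to the isolated evolutions of $Z'$ and $Z''$. These evolutions do not depend on $a$.

The merger takes place at a time $r=\tau(Z)\in[\max(\tau',\tau''),t]$, between some $i\in S$ and $j\in S^c$. Hence, for some $\omega\in\mathbb S^{d-1}$,
$$a=\Psi_{ij}(r,\omega):=\frac{\varepsilon\omega-x_i'(r)+x_j''(r)}{X(r)}.$$
The map $\Psi_{ij}$ is locally Lipschitz, and $\partial_r\Psi_{ij}=-(v_i'+\Psi_{ij}-v_j'')/X$. Its Jacobian is therefore
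$$\varepsilon^{d-1}X(r)^{-d}\,\big|(v_i'(r)+\Psi_{ij}-v_j''(r))\cdot\omega\big|.$$
Fix $Z'$ and $Z''$. By the area formula, the integral of $me^{-\lambda(\tau)m}$ over those $a$ that produce such a merger is at most
$$\varepsilon^{d-1}\sum_{i,j}\int_T^t\int_{\mathbb S^{d-1}}\mathbf 1_{\tau'\le r}\mathbf 1_{\tau''\le r}\,X(r)^{-d}\Big[m\,e^{-\lambda(r)m}\,|v_i'(r)+a-v_j''(r)|\Big]_{a=\Psi_{ij}(r,\omega)}d\omega\,dr.\tag{3.4}$$

We bound the bracket uniformly in $a$. Put $u=\bar v'+a-\bar v''$ and $q=\frac{kl}n|u|^2\ge\frac12|u|^2$. Then
$$m=m'+m''+q\le(m'+m'')(1+q),$$
$$|v_i'+a-v_j''|\le(1+|v_i'-\bar v'|)\,(1+|v_j''-\bar v''|)\,(1+\sqrt{2q}).$$
The function $(1+q)(1+\sqrt{2q})e^{-bq/2}$ is bounded. So the bracket is at most
$$C(m'+m'')\,e^{-\lambda(r)(m'+m'')}\,(1+|v_i'(r)-\bar v'|)\,(1+|v_j''(r)-\bar v''|).$$
Because $m'$ is conserved, $\sum_i(1+|v_i'(r)-\bar v'|)\le2m'$, and similarly for $Z''$. Thus (3.4) is at most
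$$C\varepsilon^{d-1}\int_T^t\mathbf 1_{\tau'\le r}\mathbf 1_{\tau''\le r}\,X(r)^{-d}\,m'm''(m'+m'')\,e^{-\lambda(r)(m'+m'')}\,dr.$$
Integrate using (3.3) and $\mu\varepsilon^{d-1}=1$, and sum over the $\binom nk$ choices of $S$. This gives $C\int_T^tX^{-d}(W_kV_l+V_kW_l)\,dr$. Summing over $k$ proves (3.2).

**Step 3: cluster integrals.** By (3.1), $V_k(r)\le U_k(t)$ for $r\le t$, and $\int_T^tX^{-d}W_l\le\frac{2\kappa}bU_l(t)$. So (3.2) gives
$$U_n(t)\le\frac{2C_0\kappa}b\sum_{k+l=n}U_k(t)\,U_l(t).$$
This is the Catalan recursion. The $(n-1)$-st Catalan number is at most $4^{n-1}$, so induction gives
$$V_n(t)\le U_n(t)\le(8C_0\kappa/b)^{n-1}.$$

Now restore the overall translation. We have $\sum|v_i|^2=m-n+n|\bar v|^2$ and $\int e^{-bn|\bar v+a|^2}da\le(\pi/b)^{d/2}$. Using $m\ge1$ and $\lambda\le b$, and letting $t\uparrow T'$, we obtain for $n\ge2$
$$\frac{\mu^n}{n!}\int_{\{\tau<T'\}}g^{\otimes n}\,dZ\le\mu\Big(\frac\pi b\Big)^{d/2}e^{bn}\int_{\{\tau<T'\}}e^{-bm}\,d\nu_n\le\mu\,(C_1\kappa)^{n-1},\tag{3.5}$$
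with some $C_1\ge1$.

**Step 4: summation.** Let $\psi=1$ on one-particle configurations, and let $\psi=\kappa^{-n/2}\mathbf 1_{\tau<T'}$ on configurations of $n\ge2$ particles. Each component of the collision graph on $I$ moves as an isolated system during $I$. Hence, almost everywhere,
$$\mathbf 1_{\mathcal D_N}\,\kappa^{-K_I/2}\le\sum_{\mathcal P}\prod_{S\in\mathcal P}\psi(Z_S),$$
where $\mathcal P$ runs over the partitions of $\{1,\dots,N\}$. The exponential formula and (3.5) give
$$\int\kappa^{-K_I/2}\,d\Lambda_g\le\exp\Big(\sum_{n\ge1}\frac{\mu^n}{n!}\int\psi\,g^{\otimes n}\Big)\le\exp\Big(\mu\Big(\frac\pi b\Big)^{d/2}+\mu C_1\sum_{n\ge2}(C_1\sqrt\kappa)^{n-2}\Big).$$
This proves the proposition when $C_1\sqrt\kappa\le\frac12$. Otherwise $\kappa^{-K_I/2}\le(2C_1)^N$, and the integral is at most $\exp(2C_1\mu(\pi/b)^{d/2})$. ∎

## 4. Transfer to the actual gas

**Lemma 7.** *Let $I_1,\dots,I_J$ be intervals with left endpoints $T_j$ and with $\kappa(I_j)\le\kappa<1$. Let $b>0$, and let $h>0$ be a probability density. Suppose an integrable random variable $Y$ satisfies, almost surely,*
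$$\sum_i\log\frac{f_0(z_i(0))\,e^{b|v_i(0)|^2}}{h(w_i(T_j))}\le Y\qquad\text{for all }j.\tag{4.1}$$
*Then*
$$\tfrac12\log(1/\kappa)\ \mathbb E\max_jK_{I_j}\le C(d,b)\,\mu+\log J+\mathbb EY.$$

*Proof.* Let $g_j$ be the function of Proposition 6 for $I_j$. Conservation of energy and (4.1) give
$$e^{-Y}f_0^{\otimes N}(Z(0))\le g_j^{\otimes N}(Z(T_j)).$$
The flow preserves Lebesgue measure on $\mathcal D_N$, and $\mathcal Z\ge1$. Therefore
$$\mathbb E\big[e^{-Y}\kappa^{-K_{I_j}/2}\big]\le\int\kappa(I_j)^{-K_{I_j}/2}\,d\Lambda_{g_j}\le e^{C\mu}.$$
Summing over $j$ yields
$$\mathbb E\exp\Big(\tfrac12\log(1/\kappa)\max_jK_{I_j}-Y\Big)\le Je^{C\mu}.$$
Jensen's inequality finishes the proof. ∎

**Proof of Theorem 3.** Take $J=1$, $I_1=[T,\infty)$, $\kappa=(1+T)^{-1}$, $b=1$ and $h=\pi^{-d/2}e^{-|w|^2}$. By Lemma 5, condition (4.1) holds with
$$Y=\sum_i\Big(\log^+f_0(z_i(0))+|v_i(0)|^2+|v_i(0)-x_i(0)|^2+\tfrac d2\log\pi\Big).$$
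By (1.1), $\mathbb EY\le C_d\,\mu\mathcal H$. Apply Lemma 7. ∎

When $f_0$ has no spatial moment, we use the freedom to choose $h$.

**Proposition 8.** *Assume (H). There is $C=C(f_0)$ such that for all $T,R\ge1$,*
$$\mu^{-1}\mathbb EK_{[T,\infty)}\le C\Big(\frac{\log(2+R)}{\log(1+T)}+\frac1{R^2}+\int_{|x|>R}f_0+\int_{|x-Tv|>R}f_1^\varepsilon(T)\Big).\tag{4.2}$$
*If $[0,T)$ is divided into $J>T$ equal intervals $I_j$, then*
$$\limsup_{\varepsilon\to0}\ \mu^{-1}\,\mathbb E\max_jK_{I_j}\le\frac{C\log(2+T)}{\log(J/T)}.\tag{4.3}$$

*Proof.* Let $c_k=\sup_{|x-k|\le\sqrt d,\,v}e^{\beta|v|^2}f_0$. By (H), $\sum c_k<\infty$. Let $h$ be the probability density proportional to $\sum_kc_k(1+|w+k|)^{-d-1}$. Keeping only a lattice point $k$ nearest to $x$ shows that
$$f_0(x,v)\,e^{\beta|v|^2}\le C\,h(w)\,(1+|w+x|)^{d+1}\qquad\text{for all }x,v,w.$$
So with $b=\beta$ and $T_j=t$, the left side of (4.1) is at most
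$$Y_t=CN+(d+1)\sum_i\log(1+|\xi_i(t)|),$$
where
$$\xi_i(t)=w_i(t)+x_i(0)=X(t)v_i(t)-\int_0^tv_i(r)\,dr.$$
Let $\mathcal E=\sum|v_i|^2$, which is conserved. At all times $\sum|v_i|\le\frac12(N+\mathcal E)$. Hence
$$\sum_i|\xi_i(t)|\le X(t)(N+\mathcal E),\qquad\text{and}\qquad\log(1+|\xi_i(t)|)\le\log X(t)+\frac{|\xi_i(t)|}{X(t)}.\tag{4.4}$$
For all $t\le T$, this gives $Y_t\le C\log(2+T)(N+\mathcal E)$. Lemma 7 with $\kappa=T/J$, together with (1.1), proves (4.3).

For (4.2), let $N_{\rm bad}$ be the number of $i$ with $|\xi_i(T)|>3R$. Applying (4.4) only to these particles gives
$$Y_T\le C\big(N\log(2+R)+\mathcal E+N_{\rm bad}\log(1+T)\big).$$
Now
$$\xi_i(T)=v_i(T)+x_i(0)-(x_i(T)-Tv_i(T)).$$
For a bad particle, one of these three vectors has length greater than $R$. By conservation of energy and (1.1),
$$\mu^{-1}\mathbb EN_{\rm bad}\le\frac1{R^2}\int|v|^2f_0+\int_{|x|>R}f_0+\int_{|x-Tv|>R}f_1^\varepsilon(T).$$
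Lemma 7 with $J=1$ and $\kappa=(1+T)^{-1}$ proves (4.2). ∎

## 5. Proof of Theorem 2

Let $T\le t\le\infty$ and write $K=K_{[T,\infty)}$. At most $K$ particles have $z_i^\sharp(t)\ne z_i^\sharp(T)$. At most $sKN^{s-1}$ ordered $s$-tuples contain such a particle. Test against functions bounded by $1$, and use Cauchy–Schwarz, $K\le N$ and (1.1). This gives
$$\|f_s^{\varepsilon\sharp}(t)-f_s^{\varepsilon\sharp}(T)\|_{L^1}\le2s\,\mu^{-s}\,\mathbb E[KN^{s-1}]\le C_s\big(\mu^{-1}\mathbb EK_{[T,\infty)}\big)^{1/2}.\tag{5.1}$$

For $t=\infty$, read this first as a bound in total variation. For fixed $\varepsilon$ there are almost surely finitely many collisions, so $\mathbb EK_{[T,\infty)}\to0$ by dominated convergence. Hence $f_s^{\varepsilon\sharp}(\infty)$ is an $L^1$ function, and it is the $L^1$ limit of $f_s^{\varepsilon\sharp}(T)$. Note also that passing to $\sharp$ variables preserves $L^1$ norms.

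**(a) implies (b).** By (a), $f^\sharp$ is a uniform limit of the $L^1$-valued functions $f_1^{\varepsilon\sharp}$. Each of these converges as $t\to\infty$, so $f^\sharp$ does too.

**(b) implies (c).** We have $\int_{|x-Tv|>R}f(T)=\int_{|x|>R}f^\sharp(T)$. By (b), this tends to $0$ whenever $T,R\to\infty$. Take $T_k=e^k$ and $R_k=k$.

**(c) implies (d).** The function
$$\delta(T)=\limsup_{\varepsilon\to0}\mu^{-1}\mathbb EK_{[T,\infty)}$$
is nonincreasing. Apply (4.2) with $(T,R)=(T_k,R_k)$, and let $\varepsilon\to0$ using (1.2). Then (c) gives $\delta(T_k)\to0$.

**(d) implies all the conclusions of Theorem 1, including (a).** Let $\varepsilon\to0$ in (5.1), with $t<\infty$ fixed. By (1.2),
$$\|f^\sharp(t)^{\otimes s}-f^\sharp(T)^{\otimes s}\|_{L^1}\le C_s\,\delta(T)^{1/2}\qquad(t\ge T).\tag{5.2}$$
So $f^\sharp(t)$ converges in $L^1$, and (5.2) also holds for $t=\infty$.

Use (1.2) on $[0,T]$. For $t\ge T$, compare with time $T$ using (5.1) and (5.2). We get
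$$\limsup_{\varepsilon\to0}\ \sup_{0\le t\le\infty}\|f_s^{\varepsilon\sharp}(t)-f^\sharp(t)^{\otimes s}\|_{L^1}\le2C_s\,\delta(T)^{1/2}.$$
Letting $T\to\infty$ proves (1.3) and the convergence at $t=\infty$.

For (1.4), assume $|\phi|\le1$. Put $\pi(t)=\mu^{-1}\sum_i\phi(z_i^\sharp(t))$ and $\ell(t)=\int f^\sharp(t)\phi$. The cases $s=1,2$ show that $\mathbb E|\pi(t)-\ell(t)|^2\to0$ for each fixed $t$.

Take the intervals $I_1,\dots,I_J$ of (4.3), and add $I_{J+1}=[T,\infty)$. On the closure of each interval, $\pi$ differs from its value at the left endpoint by at most
$$\Delta_\varepsilon=2\mu^{-1}\max_{j\le J+1}K_{I_j}.$$
Taking expectations and letting $\varepsilon\to0$, the same is true of $\ell$ with the bound $\limsup_\varepsilon\mathbb E\Delta_\varepsilon$. There are finitely many left endpoints, so
$$\limsup_{\varepsilon\to0}\mathbb E\sup_t|\pi(t)-\ell(t)|\le2\limsup_{\varepsilon\to0}\mathbb E\Delta_\varepsilon\le\frac{4C\log(2+T)}{\log(J/T)}+4\delta(T).$$
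Let $J\to\infty$, and then $T\to\infty$. ∎

## 6. Proof of Theorem 1

Under (H) and (B) we have $\mathcal H<\infty$, so Theorem 3 gives condition (d) of Theorem 2. Under (A), the next proposition gives condition (b), because $\partial_tf^\sharp=Q(f,f)^\sharp$.

**Proposition 9.** *If (H) holds and $f$ is a global regular solution satisfying (A), then $Q(f,f)\in L^1((0,\infty)\times\mathbb R^{2d})$.*

*Proof.* Let $\varrho(t,x)=\int(1+|v|)f\,dv$. By (A) and the bounds on mass and energy, $\varrho(t)$ is bounded in $L^1\cap L^\infty$, uniformly in $t$. Since $\int|Q(f,f)|\,dv\le C\varrho^2$, it suffices to prove that $\varrho\in L^2_{t,x}$.

**Step 1: compensated integrability.** For $F=F(v)\ge0$, put
$$\mathsf S[F]=\int(1,v)\otimes(1,v)\,F\,dv.$$
Serre's theorem [16, Theorem 3.1] states the following. Let $\mathsf S\in L^1\cap L^{1+1/d}_{\rm loc}$ be a symmetric, positive semidefinite $(1+d)\times(1+d)$ matrix field on $(0,T)\times\mathbb R^d$. Suppose its rows are divergence-free in $(t,x)$, and its first row is $(\rho,j)$. Then
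$$\int_0^T\!\!\int(\det\mathsf S)^{1/d}\,dx\,dt\le c_d\big(\|j(0)\|_{L^1}+\|j(T)\|_{L^1}\big)\,\|\rho(0)\|_{L^1}^{1/d}.$$

The field $\mathsf S[f]$ is bounded, and it is integrable on each slab. Its rows are divergence-free by local conservation of mass and momentum. The right side above is bounded independently of $T$. Hence $(\det\mathsf S[f])^{1/d}\in L^1((0,\infty)\times\mathbb R^d)$.

Next, let $F$ have mass $\rho>0$, and let $F/\rho$ have mean $u$ and covariance $\Sigma$. Then $\det\mathsf S[F]=\rho^{d+1}\det\Sigma$. By Markov's inequality, at least half the mass lies in the ellipsoid $(v-u)\cdot\Sigma^{-1}(v-u)\le2d$. So $\rho\le C\|F\|_\infty(\det\Sigma)^{1/2}$, that is,
$$\rho^{d+3}\le C\|F\|_\infty^2\det\mathsf S[F].$$
Apply this to $F=f\mathbf 1_{|v|\ge k}$. Since $0\le\mathsf S[F]\le\mathsf S[f]$, we get
$$\int_{|v|\ge k}f\,dv\le Ce^{-2bk^2/(d+3)}\,(\det\mathsf S[f])^{1/(d+3)}.$$
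Summing over integers $k\ge0$ gives $\varrho^{d+3}\le C\det\mathsf S[f]$. Therefore
$$\varrho\in L^{1+3/d}((0,\infty)\times\mathbb R^d).\tag{6.1}$$
Since $\varrho$ is bounded, this finishes the proof for $d\ge3$. From now on $d=2$, and (6.1) says that $\varrho\in L^{5/2}_{t,x}$.

**Step 2: the gain term in dimension two.** We claim that for almost every $(t,x)$,
$$\|(1+|v|)^3Q^+(f,f)\|_{L^2_v}\le C\varrho^{5/3}.\tag{6.2}$$
We may assume $\varrho>0$. Substitute $v_*=v-r\omega+u\omega^\perp$ with $r>0$ and $u\in\mathbb R$. Then
$$Q^+(v)=\int_{\mathbb S^1}\alpha_\omega(v)\,\gamma_\omega(v\cdot\omega)\,d\omega,$$
where
$$\alpha_\omega(v)=\int_0^\infty rf(v-r\omega)\,dr,\qquad\gamma_\omega(p)=\int_{\mathbb R}f(p\omega+u\omega^\perp)\,du.$$
Polar coordinates and Fubini's theorem give three bounds:
$$\int_{\mathbb S^1}\alpha_\omega(v)\,d\omega=\int f\,dv\le\varrho,$$
$$\int_{\mathbb R}\alpha_\omega(p\omega+u\omega^\perp)\,du=\int(p-v\cdot\omega)_+f(v)\,dv\le(1+|p|)\varrho,$$
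$$\int_{\mathbb S^1}\int_{\mathbb R}\gamma_\omega(p)^2\,dp\,d\omega=2\iint\frac{f(v)f(v_*)}{|v-v_*|}\,dv\,dv_*\le C\varrho^{3/2}.$$
For the last inequality, split at $|v-v_*|=\varrho^{1/2}$ and use $f\le A$.

By Cauchy–Schwarz and the first bound,
$$Q^+(v)^2\le\varrho\int_{\mathbb S^1}\alpha_\omega(v)\,\gamma_\omega(v\cdot\omega)^2\,d\omega.$$
The other two bounds then give $\int_{|v|\le R}(Q^+)^2\,dv\le CR\varrho^{7/2}$ for $R\ge1$. Also, (A) gives $Q^+\le C(1+|v|)e^{-b|v|^2}$. Thus
$$\int(1+|v|)^6(Q^+)^2\,dv\le CR^7\varrho^{7/2}+Ce^{-R}.$$
Choose $R=1+\varrho^{-1/42}$. Since $\varrho$ is bounded, the right side is at most $C\varrho^{10/3}$. This proves (6.2).

**Step 3: dispersion in dimension two.** For $F(x,v)\ge0$ we have the standard bounds
$$\Big\|\int F(x-tv,v)\,dv\Big\|_{L^2_x}\le\min\Big\{t^{-1}\|F\|_{L^1_xL^2_v},\ C\|(1+|v|)^2F\|_{L^2_{x,v}}\Big\}.$$
For the first, substitute $x'=x-tv$ for $v$ and use Minkowski's inequality. For the second, use Minkowski's inequality in $v$ and then Cauchy–Schwarz.

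Let $\eta(t)=\|\varrho(t)\|_{L^2}$. Drop the loss term in Duhamel's formula, and use these bounds with (H) and (6.2). We obtain
$$\eta(t)\le\frac C{1+t}+C\int_{(t-1)_+}^t\|\varrho(r)^{5/3}\|_{L^2}\,dr+C\int_0^{(t-1)_+}\frac{\|\varrho(r)^{5/3}\|_{L^1}}{t-r}\,dr.$$
The first two terms lie in $L^2_t\cap L^\infty_t$, because $\varrho^{10/3}\le C\varrho^{5/2}$. Hölder's inequality and the bound on $\|\varrho\|_{L^1}$ give
$$\|\varrho^{5/3}\|_{L^1}\le C\eta^{4/3},\qquad \eta^3\le C\int\varrho^{5/2}\,dx.$$
In particular $\eta\in L^3$.

The kernel $t^{-1}\mathbf 1_{t\ge1}$ lies in $L^q$ for every $q>1$. By Young's inequality, convolution with it maps $L^{p_1}$ into $L^{p_2}$ whenever $p_2>p_1\ge1$. Since $\eta^{4/3}\in L^{9/4}$, we get $\eta\in L^{5/2}$. Then $\eta^{4/3}\in L^{15/8}$, and a second application gives $\eta\in L^2$. Thus $\varrho\in L^2_{t,x}$. ∎

This completes the proof of Theorem 1.

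## 7. Proof of Theorem 4

The existence argument uses a classical time-dependent Gaussian weight. Related existence results near global Maxwellians are in [3, 11], and [3] announces an extension to large mass. We claim no novelty for the existence part of (i). Part (ii) adapts the idea of weakly inhomogeneous data from [2].

Let $L\ge1$, and use the moving frame with $X=1+Lt$:
$$\sigma=1-\frac1X,\qquad y=\frac xX,\qquad w=Xv-Lx,\qquad f=L\,F(\sigma,y,w).$$
Along free flight, $\dot\sigma=LX^{-2}$, $\dot y=wX^{-2}$ and $\dot w=0$. Also $Q(f,f)=L^2X^{-d-1}Q(F,F)$. So the Boltzmann equation for $0\le t<\infty$ becomes
$$DF=(1-\sigma)^{d-1}Q(F,F),\qquad D=\partial_\sigma+L^{-1}w\cdot\nabla_y,\qquad0\le\sigma<1.\tag{7.1}$$

Put $H=1+|w|^2+|y-\sigma w/L|^2$. Then $DH=0$, and $H$ is a collision invariant in $w$. Moreover,
$$\tfrac13(1+|y|^2+|w|^2)\le H\le3(1+|y|^2+|w|^2).$$
Since $v=Ly+w/X$, we have $|v|^2\le6L^2H$. Hence any solution of (7.1) with $|F|\le Ce^{-bH}$ gives a global regular solution satisfying (A).

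**Lemma 10.** *For $b,A_0>0$ there is $\delta_0>0$, independent of $L\ge1$, with the following property. Suppose that $DG=(1-\sigma)^{d-1}Q(G,G)+E$, and that for some $\delta\le\delta_0$,*
$$|G|\le A_0e^{-2bH},\qquad|E|\le\delta e^{-2bH},\qquad|F_0-G(0)|\le\delta e^{-2bH(0)}.$$
*Then (7.1) has a solution with data $F_0$ such that $|F-G|\le(\delta/\delta_0)e^{-bH}$.*

*Proof.* Let $M=e^{-b(2-\sigma)H}$ and $\Theta=e^{p\sigma}M$, where $p>0$ is chosen below. Since $M'M_*'=MM_*$ and $M\le e^{-b|w|^2}$,
$$Q^+(M,M)=Q^-(M,M)\le C\sqrt H\,M.$$
Also
$$D\Theta=(bH+p)\Theta\ge2\sqrt{bpH}\,\Theta.$$
Use the norm $\|R\|=\operatorname{ess\,sup}|R|/\Theta$. Define $\mathcal TR$ by
$$D(\mathcal TR)=(1-\sigma)^{d-1}\big[Q(G+R,G+R)-Q(G,G)\big]-E,\qquad\mathcal TR(0)=F_0-G(0).$$
Then $\|\mathcal T0\|\le2\delta$.

If $\|R_1\|,\|R_2\|\le e^{-p}$, then $|G+R_i|\le(A_0+1)M$. By bilinearity,
$$|D(\mathcal TR_1-\mathcal TR_2)|\le C(A_0+1)\sqrt H\,\Theta\,\|R_1-R_2\|\le\frac{C(A_0+1)}{2\sqrt{bp}}\,\|R_1-R_2\|\,D\Theta.$$
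Choose $p$ so that the fraction is at most $\frac12$, and set $\delta_0=e^{-p}/4$. Integrating along characteristics shows that $\mathcal T$ is a contraction of the ball $\|R\|\le4\delta$ into itself. Its fixed point satisfies $|R|\le4\delta e^pe^{-bH}$. Take $F=G+R$. ∎

**Proof of (i).** Take $L=1$. Let $G$ be the global Maxwellian $\alpha e^{-|v|^2-|x-tv|^2}$, written in the moving frame. Then $DG=Q(G,G)=0$.

At $t=0$ we have $H\le1+3(|x|^2+|v|^2)$. Take $b=\frac16\min(1,c)$. Then $G\le\alpha e^{2b}e^{-2bH}$ initially, and hence for all $\sigma$. The initial perturbation is at most $\delta e^{2b}e^{-2bH}$. So Lemma 10 applies with $E=0$ when $\delta$ is small.

**Proof of (ii).** The data satisfy (H), and $F_0=\chi(y)\Gamma_0(w)$. Let $\Gamma(r,w)$ be the mass- and energy-preserving solution of the homogeneous equation
$$\partial_r\Gamma=Q(\Gamma,\Gamma),\qquad\Gamma(0)=\Gamma_0.$$
Gamba, Panferov and Villani [9] prove, in particular for three-dimensional hard spheres, that a Gaussian upper bound on $\Gamma_0$ implies $0\le\Gamma(r,w)\le C'e^{-c'|w|^2}$ for all $r\ge0$, with some $C',c'>0$. Set
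$$\vartheta(\sigma)=\int_0^\sigma(1-r)^2\,dr,\qquad G(\sigma,y,w)=\chi(y)\,\Gamma(\chi(y)\vartheta(\sigma),w).$$
Then $G(0)=F_0$ and $\partial_\sigma G=(1-\sigma)^2Q(G,G)$. The error in Lemma 10 is therefore
$$E=L^{-1}\,(w\cdot\nabla\chi)\,\big[\Gamma+\chi\vartheta\,Q(\Gamma,\Gamma)\big](\chi\vartheta,w).$$
Since $\chi$ has compact support, there are $b,A_0>0$, independent of $L$, such that
$$|G|\le A_0e^{-2bH},\qquad|E|\le A_0L^{-1}e^{-2bH}.$$
Lemma 10 applies for $L\ge\max(1,A_0/\delta_0)$. It gives a global solution with $|F-G|\le CL^{-1}e^{-bH}$. ∎

## References

1. R. K. Alexander, *The infinite hard-sphere system*, Ph.D. thesis, University of California, Berkeley, 1975.
2. L. Arkeryd, R. Esposito, M. Pulvirenti, *The Boltzmann equation for weakly inhomogeneous data*, Comm. Math. Phys. 111 (1987).
3. C. Bardos, I. M. Gamba, F. Golse, C. D. Levermore, *Global solutions of the Boltzmann equation over $\mathbb R^D$ near global Maxwellians with small mass*, Comm. Math. Phys. 346 (2016); arXiv:1409.1430.
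4. T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, *Cluster expansion for a dilute hard sphere gas dynamics*, J. Math. Phys. 63 (2022); arXiv:2205.04110.
5. Y. Deng, Z. Hani, X. Ma, *Long time derivation of the Boltzmann equation from hard sphere dynamics*, arXiv:2408.07818; to appear in Ann. of Math.
6. Y. Deng, N. Jiang, Y. Wu, *Long time derivation of the Boltzmann equation from dynamics of short-range potentials*, arXiv:2611.20208.
7. R. Denlinger, *Virial estimates for hard spheres*, arXiv:1605.00607.
8. R. Duan, Z. Zhang, *Solutions to a moving boundary problem on the Boltzmann equation*, arXiv preprint, December 2018.
9. I. M. Gamba, V. Panferov, C. Villani, *Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation*, Arch. Ration. Mech. Anal. 194 (2009).
10. M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, *Nonlinear diffusion limit for a system with nearest neighbor interactions*, Comm. Math. Phys. 118 (1988).
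11. L.-B. He, W.-W. Li, *Global stability and scattering theory for non-cutoff Boltzmann equation with soft potentials in the whole space: weak collision regime*, arXiv:2309.01496.
12. R. Illner, *On the number of collisions in a hard sphere particle system in all space*, Transport Theory Statist. Phys. 18 (1989).
13. R. Illner, M. Pulvirenti, *Global validity of the Boltzmann equation for a two-dimensional rare gas in vacuum*, Comm. Math. Phys. 105 (1986); erratum and improved result, Comm. Math. Phys. 121 (1989).
14. O. E. Lanford, *Time evolution of large classical systems*, Lecture Notes in Physics 38, Springer, 1975.
15. OpenAI, *The Boltzmann–Grad limit for stable radial potentials on regular kinetic intervals*, preprint, 2026, github.com/openai/math.
16. D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré C Anal. Non Linéaire 35 (2018); arXiv:1705.00331.
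17. H. Yin, W. Zhao, *The global existence and large time behavior of smooth compressible fluid in an infinitely expanding ball, III: the 3-D Boltzmann equation*, arXiv:1706.01186.
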